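\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\Pow}{\mathcal{P}}
\newcommand{\ZF}{\mathrm{ZF}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\GCH}{\mathrm{GCH}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\DC}{\mathrm{DC}}
\newcommand{\AC}{\mathrm{AC}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\pat}{\operatorname{pat}}
\newcommand{\code}{\operatorname{code}}
\newcommand{\res}{\mathbin{\upharpoonright}}
\newcommand{\cat}{{}^\frown}

\begin{document}

\title[CH Without a Wellordering]{The Continuum Hypothesis Without a
Wellordering: A Solution of Specker's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is consistent with $\ZF$ that some set $X$ cannot be wellordered although
no cardinality lies strictly between $X$ and its power set. This answers a
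question of \textsc{Specker} from 1954. No large cardinals are needed. The set
$X$ can be a set of reals; alternatively the model can satisfy $\DC_\nu$ for
any prescribed cardinal $\nu$. We adjoin a set $A$ of \textsc{Cohen} subsets of
a regular cardinal $\kappa$, collapse an interval of cardinals to $\kappa$, and
pass to a symmetric submodel which contains $A$ but is independent of the
choice of the generic collapse. The set $X$ is a sum of reduced powers of $A$.
\end{abstract}

\maketitle

In \cite{GK}, \textsc{Moti Gitik} and \textsc{Peter Koepke} showed, without
large cardinals, that local instances of the generalized continuum hypothesis
lose much of their force when the axiom of choice is dropped: $\GCH$ below
$\aleph_\omega$ is compatible with a surjection from $\Pow(\aleph_\omega)$ onto
any prescribed cardinal. \textsc{Anne Fernengel} and \textsc{Koepke}
\cite{FK1,FK2} developed this into \textsc{Easton}-like theorems.

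A much older problem about the force of local instances of $\GCH$ concerns
choice itself. Write $Y\preceq Z$ if there is an injection from $Y$ to $Z$, and
$Y\approx Z$ if there is a bijection. For an infinite set $X$ let $\CH(X)$ be
the statement
\[
\forall Y\,\bigl(X\preceq Y\preceq\Pow(X)\ \rightarrow\
Y\approx X\ \vee\ Y\approx\Pow(X)\bigr).
\]
\textsc{Lindenbaum} and \textsc{Tarski} \cite{LT} announced, and
\textsc{Sierpi\'nski} \cite{Sierpinski} proved, that $\AC$ follows if $\CH(X)$
holds for all infinite $X$. \textsc{Specker} \cite{Specker} showed that the two
instances $\CH(X)$ and $\CH(\Pow(X))$ suffice to wellorder $\Pow(X)$, and he
raised the question whether $\CH(X)$ alone implies that $X$ can be wellordered.
It does not imply this for $\Pow(X)$, as \textsc{Solovay}'s model
\cite{Solovay} shows for $X=\omega$. \textsc{Kanamori} and \textsc{Pincus}
\cite{KP} give the history of the question and partial results. As far as we
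know it has remained open.

In this paper we give a negative answer, and we show that no fixed amount of
dependent choice changes it.

\begin{theorem}\label{main}
Let $V$ be a model of $\ZFC+\GCH$. In $V$, let $\mu$ and $\kappa$ be regular
cardinals with $\mu<\kappa$ or $\mu=\kappa=\omega$, and let $\theta>\kappa$ be
a limit cardinal of cofinality at least $\mu$. Then there is a model
$N\supseteq V$ of $\ZF$, without new sequences of ordinals of length $<\kappa$,
in which $\kappa^+=\theta$, $\DC_\nu$ holds for all infinite cardinals
$\nu<\mu$, and some $X\subseteq\Pow(\kappa)$ has the following properties:
\begin{enumerate}[a)]
\item $X$ cannot be wellordered;
\item $\Pow(X)\approx\Pow(\kappa)$;
\item every $Y\subseteq\Pow(\kappa)$ satisfies $Y\preceq X$ or
$Y\approx\Pow(\kappa)$.
\end{enumerate}
In particular $\CH(X)$ holds in $N$.
\end{theorem}

For $\mu=\kappa=\omega$ and $\theta=\aleph_\omega$ we obtain a set of reals
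whose cardinality $\mathfrak m$ is not an aleph, is the largest cardinality
below $2^{\aleph_0}$, and satisfies $2^{\mathfrak m}=2^{\aleph_0}$. For
$\mu=\nu^+$, $\kappa=\nu^{++}$ and $\theta=\kappa^{+\mu}$ we obtain a
counterexample together with $\DC_\nu$. Since one may start from $L$, these
results need only the consistency of $\ZF$. Theorem~\ref{shape} will show that
every counterexample whose \textsc{Hartogs} number is a successor cardinal has
the same general shape.

The proof draws on several known techniques. The model is presented by
hereditary definability, as in \cite{GK}. Lemma~\ref{support} is a form of the
continuity lemma for \textsc{Cohen}'s first model, due to \textsc{Halpern} and
\textsc{L\'evy} \cite{HL}. Lemma~\ref{large} adapts \textsc{Solovay}'s perfect
set argument, which \textsc{Truss} \cite{Truss} carried out without an
inaccessible cardinal. The idea of forcing, for uncountable $\kappa$, a tree of
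generic filters with closed quotients is due to \textsc{Schlicht}
\cite{Schlicht}. The new point is that the sets which escape the perfect set
argument all embed into one non-wellorderable set, whose power set is no larger
than $\Pow(\kappa)$.

\section{The forcing}

Fix $V,\mu,\kappa,\theta$ as in Theorem~\ref{main}. Then
$\kappa^{<\kappa}=\kappa$, and $2^{|\gamma|}<\kappa$ for all $\gamma<\mu$. Call
a forcing \emph{closed} if all descending sequences of length $<\kappa$ have
lower bounds. For $\kappa=\omega$ this is no restriction. Let
\[ C(\lambda)=({}^{<\kappa}\lambda,\supseteq) \]
be the usual collapse of $\lambda$ to $\kappa$. We identify its generic filters
with functions $h:\kappa\to\lambda$. Two forcings are \emph{equivalent} if
their Boolean completions are isomorphic. An equivalence induces a
correspondence between their generic filters, also over outer models. The
following absorption lemma is well known, see \cite{Cummings,Jech}.

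\begin{lemma}[$\ZFC$]\label{absorb}
Let $\lambda>\kappa$ be regular, and let $R$ be a closed forcing of cardinality
$\leqslant\lambda$ which forces $|\lambda|=\kappa$. Then $R$ is equivalent to
$C(\lambda)$.
\end{lemma}

\begin{proof}
Let $\dot f$ name a surjection from $\kappa$ onto the generic filter. We choose
conditions $r_t$ for the $t\in C(\lambda)$ of successor length, descending
along branches. If $t$ has length $\alpha$, let
$\{r_{t\cat\xi}\mid\xi<\lambda\}$ be a maximal antichain among the lower bounds
of $(r_{t\res(\beta+1)})_{\beta<\alpha}$, consisting of conditions which decide
$\dot f(\alpha)$. This is possible because the $\lambda$-chain condition fails
below every condition. By induction and closure, the $r_t$ of each fixed length
form a maximal antichain of $R$. Every $r\in R$ has an extension which forces
$\dot f(\alpha)=r$ for some $\alpha$, and an $r_t$ of length $\alpha+1$
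compatible with that extension forces $r$ into the generic filter. So the $r_t$
are dense in the completion of $R$, where they are ordered like a dense subset
of $C(\lambda)$.
\end{proof}

For a set $I$ let $P_I$ consist of the partial functions $p:I\times\kappa\to2$
of cardinality $<\kappa$, ordered by $\supseteq$. We call $p(i,\cdot)$ the
$i$-th \emph{row} of $p$. Let $\Sigma$ be the set of successor cardinals of $V$
strictly between $\kappa$ and $\theta$.

\begin{definition}
Let $Q$ be the product of the $C(\lambda)$, $\lambda\in\Sigma$, with supports
of cardinality $<\kappa$. Our forcing is $P=P_\kappa\times Q$.
\end{definition}

For $\lambda<\lambda'$ in $\Sigma$ let $Q_\lambda$ be the product of the
factors with index $\leqslant\lambda$, and $Q_{\lambda,\lambda'}$ that of the
factors with index in $(\lambda,\lambda']$. By $\GCH$, $|Q_\lambda|=\lambda$
and $|Q_{\lambda,\lambda'}|=\lambda'$.

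Let $G$ be $V$-generic for $P$. Since $P$ is closed, every sequence in $V[G]$
of fewer than $\kappa$ elements of $V$ belongs to $V$. So the above forcings
are the same, and are closed, in all intermediate models. Let
$a_i\in{}^\kappa2$ be the $i$-th row adjoined by $G$, and set
\[ A=\{a_i\mid i<\kappa\}. \]
The $a_i$ are pairwise distinct, and every element of ${}^{<\kappa}2$ is an
initial segment of $\kappa$ many of them.

For $S\in[\kappa]^{<\mu}$ and $\lambda\in\Sigma$ let $V[S,\lambda]$ be the
extension of $V$ by the restriction of $G$ to $P_S\times Q_\lambda$. Set
\[
T_\lambda=\bigcup_{S\in[\kappa]^{<\mu}}{}^\kappa2\cap V[S,\lambda]
\qquad\text{and}\qquad T=\bigcup_{\lambda\in\Sigma}T_\lambda .
\]
Since $|\lambda|=\kappa$ in $V[S,\lambda]$, the restriction of $G$ to
$P_S\times Q_\lambda$ is coded over $V$ by a single element of $T$.

\section{Reduced powers of $A$}

For sequences $u,v$ of the same length $\gamma$ let
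\[ \Delta(u,v)=\{\xi<\gamma\mid u(\xi)=v(\xi)\}. \]
If $\gamma<\mu$ and $\mathcal F\in V$ is a filter on $\gamma$, possibly
improper, then $\Delta(u,v)\in\mathcal F$ defines an equivalence relation on
${}^\gamma A$. Let $[u]_{\mathcal F}$ denote the class of $u$.

\begin{definition}
$X$ is the set of all quadruples $(\alpha,\gamma,\mathcal F,[u]_{\mathcal F})$
where $\alpha<\kappa$, $\gamma<\mu$, $\mathcal F\in V$ is a filter on $\gamma$,
and $u\in{}^\gamma A$.
\end{definition}

For $\mu=\omega$ this is just a copy of $\kappa\times{}^{<\omega}A$. At the end
of the proof we shall replace $X$ by a copy inside $\Pow(\kappa)$.

\section{The symmetric submodel}

Let
\[ N=\mathrm{HOD}^{V[G]}(V\cup\{A,T\}\cup T) \]
be the class of sets which are hereditarily definable in $(V[G],\in,V)$ from
$A$, $T$, and finitely many elements of $V\cup T$. This is a transitive model
of $\ZF$. It contains $T$ and $A\subseteq T$, and it includes every
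$V[S,\lambda]$.

Finitely many elements of $T$ are coded by one. So every $Y\in N$ is definable
from $A$, $T$, an element of $V$, and some $e\in T$. If $e\in V[S,\lambda]$ we
say that $Y$ is \emph{based on} $(S,\lambda)$. We then fix a
$P_S\times Q_\lambda$-name $\dot e$ for $e$, and write $\dot Y$ for the set
obtained by the same definition from $\dot e$ and the canonical names
$\dot A,\dot T$.

\begin{lemma}\label{dc}
In $V[G]$, $N$ is closed under sequences of length $<\mu$. Hence
$N\models\DC_\nu$ for all infinite $\nu<\mu$.
\end{lemma}

\begin{proof}
Consider $y_\xi\in N$ for $\xi<\gamma<\mu$. By reflection, choose for each
$\xi$ a definition of $y_\xi$ in some rank initial segment of $V[G]$, with
parameters $A$, $T$, $v_\xi\in V$ and $e_\xi\in T$. The sequence of the
formulas, the ranks and the $v_\xi$ lies in $V$, and so does a sequence of
names for the $e_\xi$. Since $\mu$ is regular and
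$\operatorname{cf}^V(\theta)\geqslant\mu$, the sequence $(e_\xi)_{\xi<\gamma}$
lies in some $V[S,\lambda]$ and is coded by an element of $T$. Thus
$(y_\xi)_{\xi<\gamma}\in N$. Witnesses for $\DC_\nu$ can now be chosen in
$V[G]$.
\end{proof}

In particular ${}^{<\mu}A$ and $X$ belong to $N$. There are at most $\kappa$
pairs $(\gamma,\mathcal F)$ in $V$. Therefore $N$ satisfies
\begin{equation}
A\preceq X,\qquad \kappa\preceq X,\qquad
\text{$X$ is a surjective image of $\kappa\times{}^{<\mu}A$}. \tag{$*$}
\end{equation}

\section{Approximating $N$}

We use two kinds of automorphisms of $P$ in $V$: permutations of the rows of
$P_\kappa$, and automorphisms of $Q$ which act on each factor separately. Both
turn a generic filter into one with the same $A$ and the same $T$.

\begin{lemma}\label{restrict}
Let $\varphi$ be a statement about $\dot A$, $\dot T$ and some
$P_S\times Q_\lambda$-names. If $(p,q)\Vdash\varphi$, then the restriction of
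$(p,q)$ to $P_S\times Q_\lambda$ forces $\varphi$.
\end{lemma}

\begin{proof}
Suppose that $(p',q')$ extends the restriction and forces $\neg\varphi$. Take a
permutation of $\kappa$ which fixes $S$ pointwise and moves the other nonempty
rows of $p$ away from those of $p'$. In each factor above $\lambda$ take an
automorphism of the tree which makes the component of $q$ comparable with that
of $q'$. The image of $(p,q)$ still forces $\varphi$, and it is compatible with
$(p',q')$. Contradiction.
\end{proof}

\begin{lemma}\label{approx}
Every set of ordinals based on $(S,\lambda)$ belongs to $V[S,\lambda]$.
Consequently, in $N$, ${}^\kappa2=T$, $\kappa^+=\theta$, and $A$ cannot be
wellordered.
\end{lemma}

\begin{proof}
By Lemma~\ref{restrict}, such a set $Y$ consists of those $\alpha$ for which
some condition in the restriction of $G$ to $P_S\times Q_\lambda$ forces
$\check\alpha\in\dot Y$. This proves the first claim and shows that
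${}^\kappa2\cap N=T$. Each $\lambda\in\Sigma$ is collapsed to $\kappa$ in $N$,
whereas $\theta$ is a cardinal in every $V[S,\lambda]$. If a wellordering of
$A$ were based on $(S,\lambda)$, then so would be every $a_i$. But
$a_i\notin V[S,\lambda]$ for $i\notin S$.
\end{proof}

Next we approximate sets of sequences from $A$. For $w\in{}^\gamma A$ and
$\alpha<\kappa$ define the \emph{truncation} and the \emph{pattern} of $w$ by
\[
w|\alpha=(w(\xi)\res\alpha)_{\xi<\gamma},\qquad
\pat(w)=\{(\xi,\eta)\in\gamma\times\gamma\mid w(\xi)=w(\eta)\}.
\]
For $\gamma<\mu$ both lie in $V$, and we also regard $w|\alpha$ as a condition
in $P_\gamma$.

\begin{definition}
A sequence $s\in{}^{<\mu}A$ is a \emph{support} of $Y\subseteq{}^{<\mu}A$ if
for every $u\in{}^{<\mu}A$ there is $\alpha<\kappa$ such that for all
$v\in{}^{<\mu}A$,
\[
v|\alpha=u|\alpha\ \wedge\ \pat(s\cat v)=\pat(s\cat u)\quad\rightarrow\quad
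(v\in Y\leftrightarrow u\in Y).
\]
\end{definition}

\begin{lemma}\label{support}
Every $Y\subseteq{}^{<\mu}A$ in $N$ has a support.
\end{lemma}

\begin{proof}
Let $Y$ be based on $(S,\lambda)$, and let $s$ enumerate $\{a_i\mid i\in S\}$.
Consider $u=(a_{f(\xi)})_{\xi<\gamma}$, where $f\in V$. We may assume $u\in Y$,
as the other case is the same argument for the complement. By
Lemma~\ref{restrict} there is $(p,q)\in G$ with $p\in P_{S\cup\ran(f)}$ which
forces $(\dot a_{f(\xi)})_{\xi<\gamma}\in\dot Y$. Choose $\alpha<\kappa$ with
$\dom(p)\subseteq\kappa\times\alpha$.

Let $v=(a_{g(\xi)})_{\xi<\gamma}$ satisfy $v|\alpha=u|\alpha$ and
$\pat(s\cat v)=\pat(s\cat u)$. By the second equation there is a permutation
$\sigma\in V$ of $\kappa$ which fixes $S$ pointwise and satisfies
$\sigma\circ f=g$. By the first equation $(\sigma p,q)\in G$. This condition
forces $(\dot a_{g(\xi)})_{\xi<\gamma}\in\dot Y$, so $v\in Y$.
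\end{proof}

\section{Coding the subsets of $X$}

For $\mu>\omega$ a set need not have a least support. To obtain a canonical
code we therefore use all its supports at once.

\begin{lemma}\label{power}
In $N$, $\Pow(X)\approx\Pow(\kappa)$.
\end{lemma}

\begin{proof}
For $Y\subseteq{}^{<\mu}A$ in $N$ let $\code(Y)$ be the set of all triples
\[ \bigl(\dom(s),\ \pat(s\cat u),\ (s\cat u)|\alpha\bigr) \]
where $s$ is a support of $Y$, $u\in Y$, and $\alpha<\kappa$. The map $\code$
belongs to $N$, and its values are subsets of one set which has cardinality
$\kappa$ in $V$.

\medskip\noindent
(1) If $\code(Y)\subseteq\code(Y')$ then $Y\subseteq Y'$.\\
\emph{Proof}. We may argue in $V[G]$. Let $u\in Y$ and let $s$ be a support of
$Y$. For each $\alpha<\kappa$ choose a support $s_\alpha$ of $Y'$, of the same
length as $s$, and some $u_\alpha\in Y'$ such that
\[
\pat(s_\alpha\cat u_\alpha)=\pat(s\cat u)\qquad\text{and}\qquad
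(s_\alpha\cat u_\alpha)|\alpha=(s\cat u)|\alpha .
\]
Since $\dom(s)$ has fewer than $\kappa$ subsets, $\Delta(s,s_\alpha)$ has a
constant value $\Delta$ for $\alpha$ in an unbounded set $B\subseteq\kappa$.
Choose $\beta\in B$ such that distinct entries of $s\cat u$ differ below
$\beta$. Then choose $\alpha\in B$ so large that distinct entries of
$s_\beta\cat u$ differ below $\alpha$, and that $\alpha$ witnesses at $u$ that
$s_\beta$ is a support of $Y'$.

We have $u_\alpha\in Y'$ and $u_\alpha|\alpha=u|\alpha$. So $u\in Y'$ will
follow from
\[ \pat(s_\beta\cat u_\alpha)=\pat(s_\beta\cat u). \]
We know that $\pat(u_\alpha)=\pat(u)$. If $u_\alpha(\eta)=s_\beta(\xi)$, then
$u(\eta)$ and $s_\beta(\xi)$ agree below $\alpha$ and hence are equal.
Conversely suppose that $u(\eta)=s_\beta(\xi)$. Then $u(\eta)$ and $s(\xi)$
agree below $\beta$ and hence are equal. So $s_\beta(\xi)=s(\xi)$, which means
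that $\xi\in\Delta$. From $u(\eta)=s(\xi)$ and the equality of patterns we get
$u_\alpha(\eta)=s_\alpha(\xi)$. Altogether
\[ u_\alpha(\eta)=s_\alpha(\xi)=s(\xi)=s_\beta(\xi), \]
as required. \emph{qed}(1)

\medskip
Thus $\Pow({}^{<\mu}A)\preceq\Pow(\kappa)$ in $N$. Using $(*)$ we obtain, in
$N$,
\[
\Pow(\kappa)\preceq\Pow(X)\preceq\Pow(\kappa\times{}^{<\mu}A)\approx
{}^\kappa\Pow({}^{<\mu}A)\preceq{}^\kappa\Pow(\kappa)\approx\Pow(\kappa).
\]
Now apply the \textsc{Cantor}--\textsc{Bernstein} theorem.
\end{proof}

\section{Small sets}

The sets $T_\lambda$ grow with $\lambda$, but in $N$ they all embed into $X$.

\begin{lemma}\label{small}
For every $\lambda\in\Sigma$ there is an injection from $T_\lambda$ to $X$ in
$N$.
\end{lemma}

\begin{proof}
Set $W=V[\emptyset,\lambda]$. For $\gamma<\mu$, every injective
$u\in{}^\gamma A$ is $W$-generic for $P_\gamma$. So $T_\lambda$ is the set of
values $\tau^u$, where $u$ is such a sequence and $\tau\in W$ is a nice
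$P_\gamma$-name for an element of ${}^\kappa2$.

Fix $\gamma$ and $\tau$, and work in $W$. Say that $\Delta\subseteq\gamma$
\emph{suffices below} $p\in P_\gamma$ if there are no $p_1,p_2\supseteq p$
which have the same rows in $\Delta$ and force different values for some
$\tau(\alpha)$. This property is inherited by supersets of $\Delta$ and by
extensions of $p$. Call $p$ \emph{stable} for $\tau$ if
\begin{enumerate}[a)]
\item any two rows of $p$ with different indices are incompatible functions;
\item every $\Delta\subseteq\gamma$ which suffices below some extension of $p$
suffices below $p$.
\end{enumerate}
Since $2^{|\gamma|}<\kappa$ and $P_\gamma$ is closed, the stable conditions are
dense. Fix a stable $p$, and let $\mathcal F$ be the family of sets which
suffice below $p$. It has cardinality $<\kappa$, so it belongs to $V$. Let $U$
be the set of $u\in{}^\gamma A$ which extend $p$. By a), all $u\in U$ are
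injective.

\medskip\noindent
(1) For $u,v\in U$: $\tau^u=\tau^v$ iff $\Delta(u,v)\in\mathcal F$.\\
\emph{Proof}. Set $\Delta=\Delta(u,v)$. If $\tau^u(\alpha)\neq\tau^v(\alpha)$,
then for large $\beta$ the conditions $u|\beta$ and $v|\beta$ show that
$\Delta$ does not suffice below $p$.

Conversely assume $\tau^u=\tau^v$. By a), $u(\xi)=v(\eta)$ implies $\xi=\eta$.
So the entries of $u$, together with the entries of $v$ outside $\Delta$, are
distinct elements of $A$. Hence $(u,v)$ is $W$-generic for the forcing of pairs
of conditions in $P_\gamma$ having the same rows in $\Delta$. Take $\beta$ such
that $u|\beta\supseteq p$ and the pair $(u|\beta,v|\beta)$ forces the two
values of $\tau$ to be equal. By b) it is enough to show that $\Delta$ suffices
below $u|\beta$.

Otherwise there are $p_1,p_2\supseteq u|\beta$ with the same rows in $\Delta$
which force different values for some $\tau(\alpha)$. Choose
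\[ r\supseteq(v|\beta)\cup\bigl(p_1\res(\Delta\times\kappa)\bigr) \]
deciding $\tau(\alpha)$, and choose $k\in\{1,2\}$ such that $p_k$ decides it
the other way. The pair $\bigl(p_k\cup(r\res(\Delta\times\kappa)),\,r\bigr)$
extends $(u|\beta,v|\beta)$ and forces the two values of $\tau$ to differ.
Contradiction. \emph{qed}(1)

\medskip\noindent
(2) $\mathcal F$ is a filter on $\gamma$, possibly improper.\\
\emph{Proof}. It contains $\gamma$ and is closed under supersets. Let
$\Delta_1,\Delta_2\in\mathcal F$. Since every row of $p$ has at least two
extensions in $A$, there are $u,v\in U$ with
$\Delta(u,v)=\Delta_1\cap\Delta_2$. Let $w\in U$ agree with $u$ on $\Delta_1$
and with $v$ elsewhere. Then $\Delta(u,w)\supseteq\Delta_1$ and
$\Delta(w,v)\supseteq\Delta_2$. By (1), $\tau^u=\tau^w=\tau^v$, and therefore
$\Delta_1\cap\Delta_2\in\mathcal F$. \emph{qed}(2)

\medskip
In $W$ there are at most $(\lambda^+)^V$ triples $(\gamma,\tau,p)$ with $p$
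stable for $\tau$. So $V[\emptyset,\lambda^+]\subseteq N$ contains an
enumeration $(\gamma_\alpha,\tau_\alpha,p_\alpha)_{\alpha<\kappa}$ of these
triples. Let $\mathcal F_\alpha$ and $U_\alpha$ be the associated filters and
sets. By genericity, every $x\in T_\lambda$ has the form $\tau_\alpha^u$ with
$\alpha<\kappa$ and $u\in U_\alpha$. Take the least such $\alpha$, and map
\[ x\longmapsto
(\alpha,\gamma_\alpha,\mathcal F_\alpha,[u]_{\mathcal F_\alpha})\in X. \]
By (1) the value does not depend on $u$, and the map is injective. The map and
its domain are definable in $N$ from $A$ and the enumeration.
\end{proof}

\section{Large sets}

For $\lambda\in\Sigma$ let $D(\lambda)$ consist of the partial functions
$f:{}^{<\kappa}2\to C(\lambda)$ of cardinality $<\kappa$, ordered by
$\supseteq$. This forcing is closed, has cardinality $\lambda$, and adjoins a
surjection $F:{}^{<\kappa}2\to C(\lambda)$. Given $F$ and a fixed
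$t\in C(\lambda)$, we associate to each $b\in{}^\kappa2$ the concatenation
\[ h_b=t\cat F(b\res0)\cat F(b\res1)\cat\cdots\cat F(b\res\alpha)\cat\cdots
\qquad(\alpha<\kappa). \]

\begin{lemma}\label{tree}
Let $W$ be one of the models $V[S,\lambda_0]$, let $R\in W$ be a closed
forcing, and let $F\times H$ be $W$-generic for $D(\lambda)\times R$. Let
$b\neq b'$ be elements of ${}^\kappa2\cap W[F\times H]$. Then
\begin{enumerate}[a)]
\item $(h_b,h_{b'})$ is $W$-generic for $C(\lambda)\times C(\lambda)$;
\item $W[F\times H]$ is a generic extension of $W[h_b]$ by a closed forcing of
cardinality at most $|D(\lambda)\times R|$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Case 1}: $\kappa=\omega$. For $d\in{}^n2$ set
$h_d=t\cat F(d\res0)\cat\cdots\cat F(d\res n)$. Let $E\in W$ be dense and open
in $C(\lambda)\times C(\lambda)$, and let $m<\omega$. Any condition in
$D(\lambda)$ can be extended to have domain ${}^{<n}2$ for some $n\geqslant m$.
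Run through the finitely many ordered pairs of distinct $d,d'\in{}^n2$, each
time lengthening the intended values at $d$ and $d'$. This gives a further
extension which forces $(h_d,h_{d'})\in E$ for all these pairs. So $F$ has this
property for arbitrarily large $n$, and a) follows. By the intermediate model
theorem \cite{Jech}, $W[F\times H]$ is a generic extension of $W[h_b]$ by a
quotient of $D(\lambda)\times R$. This proves b), since closure is vacuous.

\emph{Case 2}: $\kappa>\omega$. Take names $\dot b,\dot b'$ for $b,b'$ which
are forced to be distinct elements of ${}^\kappa2$. Call
$(f,r)\in D(\lambda)\times R$ \emph{neat} if there are a limit ordinal
$\delta<\kappa$ and distinct $d,d'\in{}^\delta2$ such that
\begin{itemize}
\item[--] $(f,r)$ forces $\dot b\res\delta=d$ and $\dot b'\res\delta=d'$;
\item[--] $\dom(f)\subseteq{}^{<\delta}2$, and $\dom(f)$ contains all proper
initial segments of $d$ and $d'$.
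\end{itemize}
Here $\delta$, $d$ and $d'$ are determined by $(f,r)$.

The neat conditions are dense. To see this, first decide a place where $\dot b$
and $\dot b'$ differ, and then build a descending sequence
$(f_n,r_n)_{n<\omega}$. At step $n$ choose $\delta_n$ above that place, above
the earlier $\delta_k$, and above the lengths of all members of $\dom(f_n)$.
Then decide $\dot b\res\delta_n$ and $\dot b'\res\delta_n$, and put their
initial segments into the domain. The union of the $f_n$, with any lower bound
of the $r_n$, is neat with $\delta=\sup_n\delta_n$.

For neat $(f,r)$ let $\pi(f,r)$ be the concatenation of $t$ and the values
$f(d\res\alpha)$, $\alpha<\delta$. Define $\pi'(f,r)$ in the same way from
$d'$. The maps $\pi,\pi'$ preserve the order, and $(f,r)$ forces their values
to be initial segments of $h_b$ and $h_{b'}$ respectively.

Suppose that $t_1\supseteq\pi(f,r)$ and $t_2\supseteq\pi'(f,r)$. Since
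$d,d'\notin\dom(f)$, we can assign the missing end segments of $t_1$ and $t_2$
to $d$ and $d'$, and then extend to a neat condition. Its images under $\pi$
and $\pi'$ extend $t_1$ and $t_2$. So $(\pi,\pi')$ is a projection from the
neat conditions into $C(\lambda)\times C(\lambda)$, which proves a).

Likewise $\pi$ is a projection, so $W[F\times H]$ is a generic extension of
$W[h_b]$ by
\[ \{(f,r)\mid(f,r)\text{ is neat and }\pi(f,r)\subseteq h_b\}. \]
A descending sequence $(f_\xi,r_\xi)$ of length $<\kappa$ in this forcing lies
in $W$. Let $f=\bigcup_\xi f_\xi$ and let $r$ be a lower bound of the $r_\xi$.
Then $(f,r)$ is neat, and
$\pi(f,r)=\bigcup_\xi\pi(f_\xi,r_\xi)\subseteq h_b$. This proves b).
\end{proof}

In the next proof it is essential that $b$ ranges over all of $T$. Thus $b$ may
depend on $F$, and on elements of $A$ which have nothing to do with $Y$.

\begin{lemma}\label{large}
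Let $Y\subseteq T$ be based on $(S_0,\lambda_0)$, and suppose that
$Y\not\subseteq T_{\lambda_0}$. Then $T\preceq Y$ in $N$.
\end{lemma}

\begin{proof}
Take $x\in Y\setminus T_{\lambda_0}$. Choose $S\supseteq S_0$ and
$\lambda>\lambda_0$ with $x\in V[S,\lambda]$, and a
$P_S\times Q_\lambda$-name $\dot x$ for $x$. By Lemma~\ref{restrict} there is
$(p,q)\in G$ with $q\in Q_\lambda$ such that

\medskip\noindent
(1) $(p,q)\Vdash\dot x\in\dot Y\ \wedge\ \dot x\notin V[S,\lambda_0]$.

\medskip
By Lemma~\ref{absorb} we can fix, in $V$, equivalences of
$Q_{\lambda_0,\lambda}$ with $C(\lambda)$ and with $D(\lambda)$. Let
$t\in C(\lambda)$ lie below the $Q_{\lambda_0,\lambda}$-part of $q$ under the
first equivalence. Let $F$ correspond to the $Q_{\lambda_0,\lambda}$-part of
$G$ under the second. Form the functions $h_b$ from $F$ and $t$.

\medskip\noindent
(2) For every $b\in T$ there is a $V$-generic filter $G^b$ on $P$ such that
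\begin{itemize}
\item[--] $G^b$ agrees with $G$ on $P_\kappa\times Q_{\lambda_0}$;
\item[--] the $Q_{\lambda_0,\lambda}$-part of $G^b$ corresponds to $h_b$;
\item[--] $V[G^b]=V[G]$, $\dot A^{G^b}=A$, and $\dot T^{G^b}=T$.
\end{itemize}
\emph{Proof}. Choose $S'\supseteq S$ and $\lambda'>\lambda$ with
$b\in V[S',\lambda']$. Let $\lambda''\in\Sigma$ be the successor of $\lambda'$
in $V$, and set $W=V[S',\lambda_0]$. Then $V[S',\lambda']=W[F\times H]$, where
$H$ is the $Q_{\lambda,\lambda'}$-part of $G$. By Lemma~\ref{tree}, $h_b$ is
$W$-generic, and $V[S',\lambda']$ is an extension of $W[h_b]$ by a closed
forcing $R'$ of cardinality $\leqslant\lambda'$. Hence $V[S',\lambda'']$ is an
extension of $W[h_b]$ by $R'\times C(\lambda'')$.

In $W[h_b]$, $\lambda''$ is still regular. By Lemma~\ref{absorb}, applied in
that model, $R'\times C(\lambda'')$ is equivalent to $Q_{\lambda,\lambda''}$.
So there is a $W[h_b]$-generic filter $H'$ on $Q_{\lambda,\lambda''}$ with
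\[ W[h_b][H']=V[S',\lambda'']. \]
Obtain $G^b$ from $G$ by replacing the $Q_{\lambda_0,\lambda}$-part with the
filter corresponding to $h_b$, and the $Q_{\lambda,\lambda''}$-part with $H'$.
The rows of $G$ outside $S'$ and its factors above $\lambda''$ are jointly
generic over $V[S',\lambda'']$. By the product lemma $G^b$ is $V$-generic and
$V[G^b]=V[G]$. The two filters have the same rows. They also yield the same
model $V[S^*,\lambda^*]$ whenever $S^*\supseteq S'$ and
$\lambda^*\geqslant\lambda''$, and hence the same $T$. \emph{qed}(2)

\medskip
By (2), all parameters in the definition of $Y$ have the same values under
$G^b$ as under $G$. So $\dot Y^{G^b}=Y$. Since $t\subseteq h_b$, we also have
$(p,q)\in G^b$. By (1),
\[ x_b:=\dot x^{G^b}\in Y\setminus V[S,\lambda_0]. \]
The value $x_b$ is computed from $h_b$ and the restriction of $G$ to
$P_S\times Q_{\lambda_0}$. That restriction and $F$ both lie in
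$V[S,\lambda]\subseteq N$. Hence the map $b\mapsto x_b$ belongs to $N$.

\medskip\noindent
(3) If $b\neq b'$ then $x_b\neq x_{b'}$.\\
\emph{Proof}. Choose $S'$ and $\lambda'$ as in (2), for $b$ and $b'$ together.
By Lemma~\ref{tree}\,a), $h_b$ and $h_{b'}$ are mutually generic over
$V[S',\lambda_0]$, and so over $V[S,\lambda_0]$. Thus
\[ V[S,\lambda_0][h_b]\cap V[S,\lambda_0][h_{b'}]=V[S,\lambda_0]. \]
If $x_b=x_{b'}$, then $x_b$ would lie in this intersection, contrary to
$x_b\notin V[S,\lambda_0]$. \emph{qed}(3)
\end{proof}

\section{Wrapping up}

\begin{proof}[Proof of Theorem~\ref{main}]
Since $V\subseteq N\subseteq V[G]$, $N$ has no new sequences of ordinals of
length $<\kappa$. Lemma~\ref{dc} gives the required dependent choices, and
Lemma~\ref{approx} gives $\kappa^+=\theta$.

Work in $N$, and identify $\Pow(\kappa)$ with ${}^\kappa2=T$. By
Lemma~\ref{power}, $\Pow(X)\approx T$. In particular $X\preceq T$, and we may
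replace $X$ by a subset of $T$. Since $A\preceq X$, Lemma~\ref{approx} shows
that $X$ cannot be wellordered. This proves a) and b).

For c), let $Y\subseteq T$ be based on $(S,\lambda)$. If $Y\subseteq T_\lambda$,
then $Y\preceq X$ by Lemma~\ref{small}. Otherwise $T\preceq Y$ by
Lemma~\ref{large}, and so $Y\approx T$.

Finally suppose that $X\preceq Y\preceq\Pow(X)$. By b), $Y$ is equinumerous
with a subset of $T$. By c) and the \textsc{Cantor}--\textsc{Bernstein}
theorem, $Y\approx X$ or $Y\approx\Pow(X)$.
\end{proof}

\section{Discussion and Remarks}

The construction of \cite{GK} preserves cardinals and takes place at
$\aleph_\omega$, whereas ours collapses cardinals and takes place at a regular
cardinal. Classical arguments explain this difference. Let $\aleph(X)$ be the
\textsc{Hartogs} number of $X$, the least ordinal which does not inject
into~$X$.

\begin{theorem}[$\ZF$]\label{shape}
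Suppose that $\CH(X)$ holds, that $X$ cannot be wellordered, and that
$\aleph(X)=\nu^+$ for an infinite cardinal $\nu$. Then
$\Pow(X)\approx\Pow(\nu)$, and $\nu^+$ does not inject into $\Pow(\nu)$.
Consequently $\nu^+$ is a limit cardinal in $L$, and if $\nu$ is singular then
$0^\#$ exists.
\end{theorem}

\begin{proof}
By \cite{Specker}, $\CH(X)$ implies $2\times X\approx X$, and hence
$\Pow(X)\times\Pow(X)\approx\Pow(X)$.

\medskip\noindent
(1) If $Y\preceq\Pow(X)$, then $Y\preceq X$ or $\Pow(X)\preceq Y$.\\
\emph{Proof}. The disjoint union $X\sqcup Y$ lies between $X$ and $\Pow(X)$. If
$Y\not\preceq X$, then $\CH(X)$ yields a bijection
$g:X\sqcup Y\to\Pow(X)\times\Pow(X)$. By \textsc{Cantor}'s theorem some
$z\subseteq X$ is not the first coordinate of any element of $g[X]$. Then
$\{z\}\times\Pow(X)\subseteq g[Y]$. \emph{qed}(1)

\medskip
Both alternatives of (1) fail for $Y=\nu^+$, so $\nu^+\not\preceq\Pow(X)$. In
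particular $X$ does not map onto $\nu^+$. Since $\Pow(\nu)$ does map onto
$\nu^+$, we have $\Pow(\nu)\not\preceq X$. But $\Pow(\nu)\preceq\Pow(X)$, and
(1) gives $\Pow(X)\approx\Pow(\nu)$.

For infinite $\alpha<\nu^+$ the ordinal $(\alpha^+)^L$ injects into
$\Pow(\alpha)\preceq\Pow(\nu)$, so it is smaller than $\nu^+$. Now let $\nu$ be
singular. Let $B$ be a set of ordinals which codes a short cofinal sequence in
$\nu$ and a surjection from $\nu$ onto $(\nu^+)^L$. In $L[B]$, the successor of
the singular cardinal $\nu$ is not computed correctly by $L$. By
\textsc{Jensen}'s covering theorem \cite{Jech}, $0^\#$ exists.
\end{proof}

So $\Pow(X)$ maps onto $\nu^+$ although $\nu^+$ does not inject into it. Like
the model of \cite{GK}, these counterexamples depend on the difference between
surjective and injective comparisons of size.

In our model $\aleph(X)=\theta$, because by Lemma~\ref{approx} a wellordered
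sequence from $T$ lies in some $V[S,\lambda]$. If $\theta$ is inaccessible in
$V$, the same lemma shows that it stays regular in $N$. Together with
Theorem~\ref{shape} this gives an equiconsistency: a counterexample to
\textsc{Specker}'s question whose \textsc{Hartogs} number is a \emph{regular}
successor cardinal has exactly the strength of an inaccessible cardinal.

Three questions remain. By Theorem~\ref{shape}, $\CH(X)$ implies that $X$ can
be linearly ordered when $\aleph(X)$ is a successor cardinal. Does it imply
this in general? Does $\CH(\mathbb R)$ imply that $\mathbb R$ can be
wellordered? And does $\AC$ follow if every set injects into some $X$ which
satisfies $\CH(X)$?

\end{document}
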